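# Low-rank approximation at exponential rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** A matrix product operator (MPO) describes an exponentially large matrix with few parameters. Existing low-rank approximation algorithms with guarantees in this format have cost at least proportional to the target rank, which is often exponentially large as well. This paper removes that cost. For every MPO, every target rank $r$, and every fixed $\varepsilon>0$, a deterministic polynomial-time algorithm returns an MPO of rank at most $r^{1+\varepsilon}$ whose error is within a factor $1+\varepsilon$ of the best rank-$r$ error. As an application, we obtain a classical polynomial-time approximation scheme for the von Neumann entropy of an arbitrary matrix product density operator. Both results extend to tree tensor networks. Neither can have cost polynomial in $1/\varepsilon$ unless the one-clean-qubit model of quantum computation is classically easy.

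## 1. Introduction

Tensor networks let us store certain matrices of dimension $d^n$ in memory polynomial in $n$. Camaño, Epperly, Meyer & Tropp [8] recently showed how to approximate such matrices with rigorous error bounds. Their algorithms compete with the best rank-$r$ approximation by multiplying the matrix with $O(r)$ random matrix product states. The ambient dimension drops out of the cost, but the rank remains.

In many problems, the rank is also exponential in $n$. Consider three examples.

1. Each of $n$ qubits suffers a bit flip with probability $0.01$. The state $\operatorname{diag}(0.99,0.01)^{\otimes n}$ has numerical rank about $\mathrm e^{0.056n}$.
2. A matrix product state has few Schmidt coefficients across each cut of the chain. It can have exponentially many between its even and odd sites.
3. A tensor train may be supported on $d^{n/10}$ of its $d^n$ entries. The corresponding diagonal matrix has rank $d^{n/10}$.

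These matrices are highly compressible, yet we cannot afford to list their dominant singular vectors.

> **Question.** Can we compute a near-optimal low-rank approximation in polynomial time when the rank itself is exponentially large?

It is not evident that the output even has a short description, because truncating the SVD can destroy tensor network structure. This paper answers the question affirmatively, with no assumption on the spectrum or the cores.

### 1.1 Background: Matrix product operators

Let $\mathbb F$ be $\mathbb R$ or $\mathbb C$. An MPO with $n$ sites, physical dimension $d\ge2$, and bond dimension $D$ is a matrix

$$
A=\sum_{\alpha_1,\dots,\alpha_{n-1}=1}^{D}G_1^{\alpha_0\alpha_1}\otimes G_2^{\alpha_1\alpha_2}\otimes\cdots\otimes G_n^{\alpha_{n-1}\alpha_n}\in\mathbb F^{d^n\times d^n},\qquad \alpha_0=\alpha_n=1.
$$

The matrices $G_c^{\alpha\beta}\in\mathbb F^{d\times d}$ form the *cores*. A matrix product state (MPS) is the analogous representation of a vector. Sums and products of two MPOs, traces, and Frobenius norms can be computed in polynomial time [17].

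Throughout, *rank* means the ordinary rank of the $d^n\times d^n$ matrix. The bond dimension does not control it: the identity has $D=1$ and full rank.

### 1.2 Main results

Our algorithms receive the cores as input. We count operations in exact arithmetic; see Section 3.1. Write $\|\cdot\|_{(p)}$ for the Schatten $p$-norm and $[\![A]\!]_r$ for a best rank-$r$ approximation.

**Theorem 1.1 (Low-rank approximation at every rank).** *Let $A$ be an MPO. Fix a target rank $1\le r\le d^n$, an exponent $1\le p<\infty$, and $\varepsilon\in(0,1]$. A deterministic algorithm uses $(ndD/\varepsilon)^{O(p/\varepsilon)}$ operations and returns an orthogonal projector $P$, in MPO format, such that*

$$
\operatorname{rank}(P)\le r^{1+\varepsilon}\qquad\text{and}\qquad \|A-PA\|_{(p)}\le(1+\varepsilon)\,\|A-[\![A]\!]_r\|_{(p)}.
$$

The bound on the cost does not depend on $r$, and it also bounds the bond dimension of $PA$. The competitor $[\![A]\!]_r$ need not have any tensor structure. The error bound is purely relative, so it remains informative when the optimal error is exponentially small.

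One motivating application in [8] is the von Neumann entropy $S(\rho)=-\operatorname{tr}(\rho\log\rho)$. Theorem 1.1 leads to a guarantee for every density matrix in MPO format.

**Theorem 1.2 (Entropy and rank).** *Let $\rho$ be a positive semidefinite (psd) MPO with unit trace, and fix $\varepsilon\in(0,1]$. A deterministic algorithm uses $(ndD/\varepsilon)^{O(1/\varepsilon)}$ operations and returns numbers $\widehat S$ and $\widehat R$ such that*

$$
S(\rho)\le\widehat S\le(1+\varepsilon)S(\rho)\qquad\text{and}\qquad \operatorname{rank}(\rho)\le\widehat R\le\operatorname{rank}(\rho)^{1+\varepsilon}.
$$

The theorem does not require a purification, translation invariance, or decay of correlations. It covers nearly pure states, states of extensive entropy, and everything between.

Some excess rank appears to be unavoidable. Theorem 3.2 shows that improving $r^{1+\varepsilon}$ to $r\exp(n^{1-\delta})$, for any fixed $\delta>0$, would give a classical algorithm for a DQC1-complete problem.

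### 1.3 The idea behind the analysis

Both theorems follow from a rank-revealing bound in the spectral norm.

**Theorem 1.3 (Rank-revealing projector).** *Let $A$ be an MPO, and set $B=2ndD^6$. For any integers $k,m\ge1$, a deterministic algorithm uses $\operatorname{poly}(n,d,D,k^{1/m})$ operations and returns an orthogonal projector $P$, in MPO format, such that*

$$
\operatorname{rank}(P)\le B^mk\qquad\text{and}\qquad\|(I-P)A\|\le B^m\sigma_k(A).
$$

*When $m=1$, it also returns an orthonormal basis of MPSs for the range of $P$.*

To see the idea, suppose that $A$ is a Kronecker product of diagonal matrices, and let $k=\kappa^m$. Its singular values are indexed by strings in $[d]^n$. Read a string from left to right. End a *phrase* as soon as it falls outside the $\kappa-1$ heaviest strings on the same sites, and then begin a new phrase. Keep the strings that complete fewer than $m$ phrases.

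At most $(nd\kappa)^m$ strings are kept, and a small automaton recognizes them. In a discarded string, each of $m$ phrases can be replaced independently by any of $\kappa$ phrases that are at least as heavy. Its weight is therefore at most $\sigma_{\kappa^m}(A)$.

A general MPO presents two obstacles. The matrices on a block of sites have no common singular vectors. They also interact with the rest of the chain through sums that can cancel. We introduce a property of subspaces, called *domination*, that overcomes both obstacles. It can be enforced on each block separately, and it multiplies across blocks.

### 1.4 Roadmap

Section 2 discusses earlier work. Section 3 presents the algorithms, their applications, and their limits. Section 4 proves Theorem 1.3 and its extension to trees. Section 5 derives Theorems 1.1 and 1.2, and Section 6 proves the hardness result.

### 1.5 Notation

The symbol $\|\cdot\|$ denotes the spectral norm, and $\|\cdot\|_{\rm F}=\|\cdot\|_{(2)}$. Singular values $\sigma_1\ge\sigma_2\ge\cdots$ are padded with zeros. Sans-serif letters denote subspaces, $\Pi(\mathsf C)$ is the orthogonal projector onto $\mathsf C$, and $\mathsf U\ominus\mathsf C$ is the orthogonal complement of $\mathsf C$ in $\mathsf U$. Calligraphic letters denote linear spaces of matrices, and $\mathcal S\otimes\mathcal R$ is the span of the Kronecker products of their elements. Logarithms are natural unless marked otherwise.

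## 2. Related work

### 2.1 Low-rank approximation of tensor network operators

The closest earlier results are those of Camaño et al. [8]. Cazeaux et al. [9] and Bujanović et al. [6] give related analyses of tensor train sketches. These methods form one vector for each dimension of the approximation, so their cost is at least linear in $r$. In return, they need only matrix–MPS products, whereas our algorithms read the cores.

Lee & Cichocki [15] and Batselier et al. [5] compute dominant singular triples in tensor train format. They do not give polynomial cost bounds at exponential rank. To our knowledge, even the existence of the approximations in Theorem 1.1 is new.

### 2.2 Entropy and other spectral functions

The entropy estimate in [8] comes from a rank-$k$ Nyström approximation. It is at most $\log k$ for $k\ge3$, so it needs $k$ exponential in $S(\rho)$ to be accurate. August, Bañuls & Huckle [2, 3] approximate spectral sums by a Lanczos process on MPOs, and Lee & Moon [16] give a tensor network method for the trace norm. These methods do not come with worst-case polynomial bounds for relative accuracy.

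There is also an elementary baseline. For a locally purified MPO, the mutual information across a cut is $O(\log D)$ [21]. Adding the entropies of blocks of length $O(\varepsilon^{-1}\log D)$ therefore gives additive error $\varepsilon n$. This is a relative guarantee only when the entropy is proportional to $n$.

Deciding whether an MPO is psd is NP-hard [13], so positivity is a promise in Theorem 1.2.

### 2.3 Origins of the techniques

The division into phrases is modeled on Tunstall's variable-to-fixed length codes [20], and the range of $P$ plays the role of Schumacher's typical subspace [18]. The form of Theorem 1.3 follows rank-revealing QR factorization [11]. Our exchange step is the barycentric spanner algorithm of Awerbuch & Kleinberg [4], a relative of the maximal-volume method [10]. Repeatedly extracting and removing such a set is the peeling technique for robust coresets [1].

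The new ingredient is a noncommutative form of peeling that bounds singular values and is stable under tensor products (Lemmas 4.2 and 4.3).

## 3. Algorithms and applications

### 3.1 Computational model

We count exact scalar operations, including comparisons and logarithms. The SVD of an explicitly stored matrix is charged a cost polynomial in its dimensions. We do not analyze rounding errors. The polynomials in our bounds have large degree, and we make no claim about practical speed.

### 3.2 Splitting a subspace by peeling

The basic subroutine receives a matrix space $\mathcal S$ and a small subspace $\mathsf U$ of the space into which these matrices map. It removes the most important directions from $\mathsf U$ in successive rounds.

**Algorithm 1 (Peel).** Set $\mathsf C_1=\mathsf U$. Round $j=1,2,\dots$ has three steps.

1. Put $\Pi=\Pi(\mathsf C_j)$. Choose a Frobenius-orthonormal basis $Z_1,\dots,Z_s$ of $\Pi\mathcal S$, with dual functionals $\varphi_1,\dots,\varphi_s$.
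2. Perform an exchange at each of $i=1,\dots,s$. Then, while some $\|Z_i\|>2$, perform an exchange at that index. An *exchange at $i$* does the following:
   - compute leading left and right singular vectors $u_i,v_i$ of $Z_i$;
   - replace $\varphi_i$ by the functional $Z\mapsto u_i^*Zv_i$;
   - replace $Z_1,\dots,Z_s$ by the basis dual to the new functionals.
3. Set
$$
\mathsf C_{j+1}=\{x\in\mathsf C_j:\ x^*LL'^*u_i=0\ \text{ for all } i\le s\text{ and all }L,L'\in\mathcal S\}.
$$

### 3.3 A rank-revealing projector via parsing

For $0\le a<b\le n$, contract the cores on sites $a+1,\dots,b$, leaving the two outer bond indices free. Let $\mathcal S_{a,b}$ be the span of the resulting matrices. Its dimension is at most $D^2$.

For each starting point $a$, the next algorithm maintains a small subspace $\mathsf K_{a,b}$ of *open* phrases. The directions that leave it at site $b$ form the subspace $\mathsf C_{a,b}$ of *closed* phrases.

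**Algorithm 2 (Parse).** Given $A,k,m$, set $\kappa=\lceil k^{1/m}\rceil$.

1. For each $a=0,\dots,n$, set $\mathsf K_{a,a}=\mathbb F$.
2. For each $a$ and each $b=a+1,\dots,n$, peel $\mathsf U=\mathsf K_{a,b-1}\otimes\mathbb F^d$ with respect to $\mathcal S_{a,b}$. Set $\mathsf C_{a,b}=\mathsf C_\kappa$ and $\mathsf K_{a,b}=\mathsf U\ominus\mathsf C_\kappa$.
3. Write $\Pi_{a,b}=\Pi(\mathsf C_{a,b})$ and $\Theta_{a,b}=\Pi(\mathsf K_{a,b})$. Return
$$
P=\sum_{j=0}^{m-1}\ \sum_{0=b_0<b_1<\cdots<b_j\le n}\Pi_{b_0,b_1}\otimes\cdots\otimes\Pi_{b_{j-1},b_j}\otimes\Theta_{b_j,n}.\tag{3.1}
$$

The sum (3.1) is never expanded. Section 4.3 expresses it as a single MPO. Theorem 1.1 uses this algorithm with $k$ moderately larger than $r$.

### 3.4 Application: Entropy of a density operator

The entropy is determined by the tail sums $\sum_{i>r}\lambda_i(\rho)$. We estimate a few of them and interpolate.

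**Algorithm 3 (Entropy).** Given $\rho$ and $\varepsilon$, set $N=d^n$ and $\delta=\varepsilon/7$.

1. Form the ranks $r_1=1$ and $r_{i+1}=\min\{N,\lfloor(r_i+1)^{1+\delta}\rfloor\}$, stopping at $N$.
2. For each $r_i$, obtain a projector $P_i$ from Theorem 1.1 with $p=1$ and accuracy $\delta$. Compute $R_i=\operatorname{tr}P_i$ and $\tau_i=\operatorname{tr}((I-P_i)\rho)$.
3. Let $F$ be the lower convex envelope of the points $(0,1)$, $(N,0)$, and $(R_i,\tau_i)$. Define $\mu_j=F(j-1)-F(j)$ for $1\le j\le N$.
4. Return the Shannon entropy $\widehat S=H(\mu)$ and the support size $\widehat R$ of $\mu$.

The vector $\mu$ is constant between the breakpoints of $F$, so the last step is a short sum.

Two consequences of Theorem 1.2 are immediate.

- **Arbitrary bipartitions.** For an MPS of bond dimension $D$, the reduced density matrix of *any* set of sites is an MPO of bond dimension at most $D^2$. Hence the entanglement entropy across every bipartition has a polynomial-time approximation scheme.
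- **General matrices.** For any nonzero MPO $A$, we may take $\rho=AA^*/\|A\|_{\rm F}^2$. This gives an approximation scheme for $\log\operatorname{rank}(A)$.

### 3.5 Extension: Tree tensor networks

A *tree tensor network operator* places a core at each node of a rooted binary tree. Each of the $n$ leaves carries a row index and a column index of dimension $d$. Each edge carries a bond index of dimension at most $D$.

**Theorem 3.1 (Trees).** *Theorems 1.1–1.3 hold for tree tensor network operators, with $B=(ndD)^{O(1)}$ and with outputs represented on the same tree.*

### 3.6 Limits on further improvement

In *normalized trace estimation*, we receive a circuit $U$ on $\nu$ qubits and must estimate $2^{-\nu}\operatorname{tr}U$ to inverse-polynomial additive error. This problem is complete for the one-clean-qubit class DQC1 [14, 19]. It is widely believed to be classically intractable.

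**Theorem 3.2 (Hardness).** *Fix $\delta\in(0,1)$, and consider complex MPOs with $d=2$ and $D\le n$. Normalized trace estimation reduces in polynomial time to each of the following tasks.*

*(a) Given a psd MPO $\rho$ with unit trace, estimate $S(\rho)$ to additive error $n^{1-\delta}$.*

*(b) Given an MPO $A$ and a rank $r$, find an MPO $\widehat A$ with $\operatorname{rank}(\widehat A)\le r\exp(n^{1-\delta})$ and $\|A-\widehat A\|_{\rm F}\le2\|A-[\![A]\!]_r\|_{\rm F}$.*

Thus Frobenius-norm approximation and entropy estimation take polynomial time for every constant $\varepsilon$, and both become DQC1-hard at $\varepsilon=n^{-\delta}$.

## 4. Analysis of the rank-revealing projector

### 4.1 Core ingredient: Dominated subspaces

In the diagonal example, a closed phrase had $\kappa$ replacements that were at least as heavy. The following definition is the general substitute.

**Definition 4.1 (Domination).** Let $\mathcal S$ be a matrix space of dimension at most $q$. A *layer* for a subspace $\mathsf C$ is a list of at most $q$ pairs of unit vectors $(u_i,v_i)$ for which there are matrices $Z_i$ with

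$$
\|Z_i\|\le2\qquad\text{and}\qquad\Pi(\mathsf C)L=\sum_i(u_i^*Lv_i)\,Z_i\quad\text{for all }L\in\mathcal S.\tag{4.1}
$$

Two layers are *decoupled* if every pair $(u,v)$ in one and every pair $(u',v')$ in the other satisfy

$$
u'^*u=0,\qquad v'^*v=0,\qquad u'^*Lv=u^*Lv'=0\quad\text{for all }L\in\mathcal S.\tag{4.2}
$$

The subspace $\mathsf C$ is *$\kappa$-dominated* with respect to $\mathcal S$ if it has $\kappa$ pairwise decoupled layers.

A layer for $\mathsf C$ is also a layer for each subspace $\mathsf C'\subseteq\mathsf C$, as we see by multiplying (4.1) by $\Pi(\mathsf C')$. If $\Pi(\mathsf C)\mathcal S=0$, we may use the empty layer any number of times.

**Lemma 4.2 (Peeling).** *Suppose that $\dim\mathcal S\le q$. In Algorithm 1, each $\mathsf C_j$ is $j$-dominated, and*

$$
\dim\mathsf C_j-\dim\mathsf C_{j+1}\le q^3.
$$

*Let the columns of $V$ be an orthonormal basis of $\mathsf U$, and let $L_1,\dots,L_q$ span $\mathcal S$. Given the Gram blocks $V^*L_\alpha L_\beta^*V$, each round costs $\operatorname{poly}(q,\dim\mathsf U)$ operations.*

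*Proof.* **Termination.** Fix a round with $s\ge1$, and put $M=\dim\mathsf U$. Let $\Delta$ be the absolute determinant of $(\varphi_1,\dots,\varphi_s)$, expressed in the initial orthonormal basis. Initially $\Delta=1$. Every functional that occurs satisfies $|\varphi_i(Z)|\le\|Z\|_{\rm F}$, so Hadamard's inequality gives $\Delta\le1$ throughout.

An exchange at $i$ multiplies $\Delta$ by $u_i^*Z_iv_i=\|Z_i\|$. Since $\varphi_i(Z_i)=1$, we have $\|Z_i\|_{\rm F}\ge1$. Since $Z_i$ has rank at most $M$, it follows that $\|Z_i\|\ge M^{-1/2}$. Thus the functionals remain independent, and $\Delta\ge M^{-s/2}$ after the first $s$ exchanges. Each further exchange more than doubles $\Delta$, so there are at most $(s/2)\log_2M$ of them.

**Each round yields a layer.** Every pair $(u_i,v_i)$ is a leading singular pair of some nonzero matrix $\Pi L^{(i)}$ with $L^{(i)}\in\mathcal S$. Therefore

$$
u_i\in\mathsf C_j,\qquad v_i\propto L^{(i)*}u_i,\qquad u_i\propto\Pi L^{(i)}v_i.\tag{4.3}
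$$

At termination, $\|Z_i\|\le2$ and $\Pi L=\sum_i\varphi_i(\Pi L)Z_i=\sum_i(u_i^*Lv_i)Z_i$. The pairs form a layer for $\mathsf C_j$, and hence for all later subspaces.

**Decoupling.** Let $(u,v)$ come from round $j$, and let $(u',v')$ come from a later round. By (4.3), $u'\in\mathsf C_{j+1}$, and there are $X,X'\in\mathcal S$ with

$$
v\propto X^*u,\qquad u\propto\Pi Xv,\qquad v'\propto X'^*u'.
$$

For every $L\in\mathcal S$, the definition of $\mathsf C_{j+1}$ gives

$$
u'^*Lv\propto u'^*LX^*u=0\qquad\text{and}\qquad u^*Lv'\propto\overline{u'^*X'L^*u}=0.
$$

The first identity also gives $v'^*v\propto u'^*X'v=0$. Since $\Pi u'=u'$, it gives $u'^*u\propto u'^*Xv=0$ as well. This proves (4.2), so rounds $1,\dots,j$ show that $\mathsf C_j$ is $j$-dominated.

**Dimension and cost.** Step 3 imposes at most $sq^2\le q^3$ linear constraints. To implement the round, represent vectors of $\mathsf U$ in the basis $V$, and represent matrices $\Pi L$ by their coefficients in the $L_\alpha$. The Gram blocks determine the Frobenius inner products, singular values, left singular vectors, and constraints. The vectors $v_i$ are never formed, because $u_i^*Zv_i=u_i^*ZZ_i^*u_i/\|Z_i\|$ at the time of the exchange. ∎

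### 4.2 Domination multiplies across blocks

**Lemma 4.3 (Tensorization).** *Let $\mathsf C$ be $\kappa$-dominated with respect to $\mathcal S$, where $\dim\mathcal S\le q$. Suppose that a matrix space $\mathcal R$ and a matrix $Q$ satisfy $\|QY\|\le\gamma\,\sigma_k(Y)$ for all $Y\in\mathcal R$. Then*

$$
\|(\Pi(\mathsf C)\otimes Q)X\|\le2q\gamma\,\sigma_{\kappa k}(X)\quad\text{for all }X\in\mathcal S\otimes\mathcal R.
$$

*Proof.* Call the left-hand side $\theta$, and assume that $\theta>0$. For each layer, (4.1) and linearity give

$$
(\Pi(\mathsf C)\otimes Q)X=\sum_iZ_i\otimes QY_i,\qquad\text{where }Y_i=(u_i^*\otimes I)X(v_i\otimes I)\in\mathcal R.
$$

By the triangle inequality, some pair in the layer satisfies $\theta\le2q\|QY_i\|\le2q\gamma\,\sigma_k(Y_i)$.

Select one such pair from each of the $\kappa$ layers. Collect the left vectors as the columns of $U$ and the right vectors as the columns of $V$, and call the associated matrices $Y^{(1)},\dots,Y^{(\kappa)}$. By (4.2), both $U$ and $V$ have orthonormal columns, and

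$$
(U^*\otimes I)\,X\,(V\otimes I)=Y^{(1)}\oplus\cdots\oplus Y^{(\kappa)}.
$$

The right-hand side has at least $\kappa k$ singular values of size at least $\theta/(2q\gamma)$. Compression cannot increase singular values, so the same holds for $X$. ∎

**Corollary 4.4 (Products of dominated subspaces).** *Let $A\in\mathcal S_1\otimes\cdots\otimes\mathcal S_j\otimes\mathcal R$, where each $\dim\mathcal S_i\le q$ and $\mathcal R$ is arbitrary. Let $\Pi_i$ project onto a subspace that is $\kappa_i$-dominated with respect to $\mathcal S_i$. Then*

$$
\|(\Pi_1\otimes\cdots\otimes\Pi_j\otimes I)A\|\le(2q)^j\,\sigma_{\kappa_1\cdots\kappa_j}(A).
$$

*Proof.* Begin with the identity $\|Y\|=\sigma_1(Y)$ on $\mathcal R$, and apply Lemma 4.3 once for each factor, from right to left. ∎

### 4.3 Proof of Theorem 1.3

Put $\chi=\kappa D^6$. By Lemma 4.2, each $\mathsf C_{a,b}$ is $\kappa$-dominated with respect to $\mathcal S_{a,b}$, and

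$$
\dim\mathsf K_{a,b}\le\chi,\qquad\dim\mathsf C_{a,b}\le d\chi.
$$

**An orthogonal decomposition.** By construction, $\Theta_{a,b-1}\otimes I_d=\Theta_{a,b}+\Pi_{a,b}$. Telescoping gives an identity on sites $a+1,\dots,n$:

$$
I=\Theta_{a,n}+\sum_{b=a+1}^n\Pi_{a,b}\otimes I.
$$

Apply it with $a=0$, then to each trailing identity, for $m$ rounds in all. We obtain

$$
I=P+\sum_{0=b_0<b_1<\cdots<b_m\le n}\Pi_{b_0,b_1}\otimes\cdots\otimes\Pi_{b_{m-1},b_m}\otimes I.\tag{4.4}
$$

The summands in (3.1) and those in the sum in (4.4) are orthogonal projectors that together add up to $I$. Their ranges are therefore mutually orthogonal, and $P$ is an orthogonal projector.

**Rank.** Use (3.1), together with $nd\ge2$ and $\kappa\le2k^{1/m}$:

$$
\operatorname{rank}(P)\le\chi\sum_{j=0}^{m-1}(nd\chi)^j\le2\chi(nd\chi)^{m-1}\le(nd\chi)^m\le B^mk.
$$

**Error.** For any $b_1<\cdots<b_m$, the MPO representation places $A$ in $\mathcal S_{b_0,b_1}\otimes\cdots\otimes\mathcal S_{b_{m-1},b_m}\otimes\mathcal R$, where $\mathcal R$ contains all matrices on the remaining sites. Corollary 4.4 applies to each term of the sum in (4.4). There are at most $n^m$ terms, and their ranges are orthogonal. Hence

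$$
\|(I-P)A\|\le n^{m/2}(2D^2)^m\,\sigma_{\kappa^m}(A)\le B^m\sigma_k(A).
$$

**Cost.** Let $V_{a,b}$ be an orthonormal basis of $\mathsf K_{a,b}$. The bases of $\mathsf K_{a,b}$ and $\mathsf C_{a,b}$ have the form $(V_{a,b-1}\otimes I_d)W$, where $W$ is an explicit isometry with at most $d\chi$ rows. We store only these isometries. The Gram blocks for $(a,b)$ follow from those for $(a,b-1)$ by compressing with the stored isometry and contracting with the core $G_b$ and its adjoint. There are $O(n^2)$ calls to Algorithm 1, each with at most $\kappa$ rounds. The total cost is $\operatorname{poly}(n,d,D,\kappa)$.

**MPO format.** Let the bond after site $c$ carry a tuple $(j,a,x,y)$. Here $j\le\min\{m-1,n\}$ counts the closed phrases, $a\le c$ is the last breakpoint, and $x,y$ index basis vectors of $\mathsf K_{a,c}$ on the row and column sides. The initial tuple is $(0,0,1,1)$. The core at site $c+1$ is the sum of two transitions.

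- It extends the open phrase by applying the isometry for $\mathsf K_{a,c+1}$ on both sides.
- If $j+1<m$, it closes the phrase by applying $WW^*$, where $W$ is the isometry for $\mathsf C_{a,c+1}$. The new tuple is $(j+1,c+1,1,1)$.

After site $n$, sum over all tuples with $x=y$. This MPO equals (3.1), and its bond dimension is at most $(n+1)^2\chi^2$.

Finally, when $m=1$, we have $P=V_{0,n}V_{0,n}^*$. The columns of $V_{0,n}$ are MPSs of bond dimension at most $\chi$. ∎

### 4.4 The tree case

We now prove Theorem 1.3 for trees. The arguments in Section 5 use only that theorem and standard contractions, so Theorem 3.1 follows.

On a tree, a phrase could border many closed phrases, which would make its matrix space too large. We prevent this by closing a phrase as soon as it borders two. To account for these early closures, we record how strongly each closed subspace is dominated.

If $k>d^n$, take $P=I$. Otherwise, set

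$$
q=D^3,\qquad h=\max\{1,\lceil(\log_2k)/m\rceil\},\qquad\chi=2^hq^3,\qquad G=\lceil\log_2(d\chi^2)\rceil.
$$

**Pieces and shells.** A *piece* is a connected set $Z$ of nodes with at most two *lower edges*, meaning edges from $Z$ to children outside $Z$. It is *ordinary* if it has at most one lower edge and does not contain the root. A piece has at most three boundary edges. Contracting its cores therefore gives a matrix space $\mathcal S_Z$ of dimension at most $q$ on the leaves that it contains.

Define subspaces by induction on the size of $Z$. If $Z$ is a leaf, set $\mathsf U_Z=\mathbb F^d$. Otherwise, deleting the top node of $Z$ leaves at most two pieces $Z'$, and we set $\mathsf U_Z=\bigotimes_{Z'}\mathsf K_{Z'}$. The empty product is $\mathbb F$. Peel $\mathsf U_Z$ with respect to $\mathcal S_Z$, and split it into *shells*

$$
\mathsf C_{Z,g}=\mathsf C_{2^g}\ominus\mathsf C_{2^{g+1}}\quad(0\le g<G),\qquad\mathsf C_{Z,G}=\mathsf C_{2^G}.
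$$

For an ordinary piece, set $\mathsf K_Z=\bigoplus_{g<h}\mathsf C_{Z,g}$ and call the grades $h,\dots,G$ *admissible*. For any other piece, set $\mathsf K_Z=0$ and call all grades admissible.

Lemma 4.2 gives $\dim\mathsf K_Z\le\chi$, so $\dim\mathsf U_Z\le2^G$. Each shell $\mathsf C_{Z,g}$ is $2^g$-dominated and has dimension at most $2^gq^3$.

**Parses.** A *parse* partitions the tree into pieces $Z_i$ with admissible grades $g_i$. Its *weight* is $\sum_ig_i$, and its space is $\bigotimes_i\mathsf C_{Z_i,g_i}$, which may be zero.

These spaces form an orthogonal decomposition of $\mathbb F^{d^n}$. To see this, decompose the space below each node inductively, allowing the top piece to carry $\mathsf K_Z$ in place of a shell. At an internal node, take the tensor product of the decompositions for its children. In each nonzero summand, each child is either closed or open with at most one lower edge. Joining the open pieces to the parent therefore produces a piece $Z$ that carries $\mathsf U_Z$. Splitting $\mathsf U_Z$ into $\mathsf K_Z$ and its admissible shells completes the step. At the root, $\mathsf K_Z=0$.

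Let $P$ project onto the sum of the spaces of all parses with weight less than $\log_2k$.

**Counting.** Order the pieces of a parse by a postorder of their top nodes. An initial segment contains every piece below any of its members, so it forms a forest. In this forest, the pieces with two lower edges are no more numerous than those with none. The latter are ordinary, unless the whole tree is a single piece. Allowing for the root, a segment with $f$ ordinary pieces has at most $2f+1$ pieces.

Each ordinary piece has grade at least $h$. Consequently, a segment of weight less than $\log_2k\le mh$ has at most $2m-1$ pieces.

A segment is determined by its top nodes and grades. With $J=2n(G+1)$, there are at most $J^{2m}$ segments having at most $2m$ pieces. In particular,

$$
\operatorname{rank}(P)\le J^{2m}q^{6m}k.
$$

**Error.** Group the remaining parses by their shortest initial segment of weight at least $\log_2k$. This segment has at most $2m$ pieces. The spaces in one group lie in the tensor product of the segment's shells with the full space on the other leaves. By Corollary 4.4, the projector $Q$ for the group satisfies $\|QA\|\le(2q)^{2m}\sigma_k(A)$. The groups are mutually orthogonal, so

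$$
\|(I-P)A\|\le J^m(2q)^{2m}\sigma_k(A).
$$

Since $h\le1+n\log_2d$, both estimates have the required form with $B=(ndD)^{O(1)}$.

**Cost.** There are $O(n^3)$ pieces. The Gram blocks for each follow by contraction from those of its subpieces, and peeling takes $2^G=\operatorname{poly}(d,D,k^{1/m})$ rounds.

To represent $P$, let the edge above a node carry the weight closed so far in its subtree, the open piece at that node (if any), and two basis indices for that piece. This takes polynomially many values. When $m=1$, every retained parse is a single piece, and the shell bases are tree tensor network states that span the range of $P$. ∎

## 5. From rank-revealing projectors to spectral quantities

### 5.1 Proof of Theorem 1.1

Write $\sigma_i=\sigma_i(A)$ and $\tau=\|A-[\![A]\!]_r\|_{(p)}$. Since the singular values decrease,

$$
\sigma_j^p\le\tau^p/(j-r)\quad\text{for }j>r.\tag{5.1}
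$$

Set $\eta=\varepsilon/2$ and $\Lambda=(4B/\varepsilon)^{p+1}$. For an integer $m\ge1$ to be chosen, put

$$
M=r+\lceil r/\eta\rceil\le2r/\eta,\qquad k=r+\lceil M(B^m/\eta)^p\rceil\le2M(B^m/\eta)^p.
$$

Apply Theorem 1.3, and write $E=(I-P)A$. Using (5.1), we find that

$$
\operatorname{rank}(P)\le B^mk\le r\Lambda^m\qquad\text{and}\qquad\|E\|\le\eta\tau M^{-1/p}.\tag{5.2}
$$

**Error.** Let $P'\preceq P$ project onto the range of $[\![PA]\!]_r$, and set

$$
E'=(I-P')A=E+(PA-[\![PA]\!]_r).
$$

Weyl's inequality gives $\sigma_i(E')\le\|E\|+\sigma_{r+i}$. We also have $\sigma_i(E')\le\sigma_i$. Use the first bound for $i\le M$ and the second for $i>M$. By Minkowski's inequality, (5.1), and (5.2),

$$
\|E'\|_{(p)}\le M^{1/p}\|E\|+\Big(\tau^p+\sum_{i=M+1}^{M+r}\sigma_i^p\Big)^{1/p}\le\eta\tau+(1+\eta)^{1/p}\tau\le(1+\varepsilon)\tau.
$$

Since $E=(I-P)E'$, the same bound holds for $E$. Thus both $P$ and $P'$ meet the error requirement.

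**Large target rank.** If $r^\varepsilon\ge\Lambda$, choose $m=\lfloor\varepsilon\log r/\log\Lambda\rfloor$ and return $P$. By (5.2), its rank is at most $r^{1+\varepsilon}$. Moreover, $r^\varepsilon<\Lambda^{2m}$, so $k^{1/m}\le r^{1/m}\Lambda\le\Lambda^{1+2/\varepsilon}$.

**Small target rank.** If $r^\varepsilon<\Lambda$, choose $m=1$. Then $k$ and $\operatorname{rank}(P)$ are at most $\Lambda^{1+1/\varepsilon}$, and Theorem 1.3 supplies an orthonormal basis $V$ of MPSs. Form $V^*AA^*V$ by contraction and diagonalize it. This yields $P'$ as a linear combination of outer products of the columns of $V$. Return $P'$, whose rank is at most $r$.

In both cases, the cost is $\Lambda^{O(1/\varepsilon)}=(ndD/\varepsilon)^{O(p/\varepsilon)}$. ∎

### 5.2 Comparing entropies through tail sums

For a probability vector $\lambda$, write $T_\lambda(k)=\sum_{i>k}\lambda_i$. The next lemma shows that entropy tolerates the two kinds of loss in Theorem 1.1.

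**Lemma 5.1 (Entropy comparison).** *Let $\lambda$ and $\mu$ be finite nonincreasing probability vectors, and let $a,c\ge1$. If $T_\mu(\lfloor k^a\rfloor)\le c\,T_\lambda(k)$ for every integer $k\ge1$, then $H(\mu)\le ac\,H(\lambda)$.*

*Proof.* Let $R$ be the support size of $\lambda$, and write $\phi(k)=\lfloor k^a\rfloor$. The hypothesis shows that $\mu$ is supported on $\{1,\dots,\phi(R)\}$. Define $w_j=\lambda_k^a$ when $\phi(k-1)<j\le\phi(k)$.

We first check that $\sum_jw_j\le1$. Summation by parts, with $\lambda_{R+1}=0$, gives

$$
\sum_jw_j=\sum_{k=1}^R\phi(k)(\lambda_k^a-\lambda_{k+1}^a)\le\sum_{k=1}^Rk^a(\lambda_k^a-\lambda_{k+1}^a)=\sum_{k=1}^R\big(k^a-(k-1)^a\big)\lambda_k^a.
$$

Let $s_k=\lambda_1+\dots+\lambda_k$. Since $s_{k-1}\ge(k-1)\lambda_k$, convexity of $x^a$ bounds the $k$th term of the last sum by $s_k^a-s_{k-1}^a$. These bounds add up to one.

Now set $\ell_k=\log(1/\lambda_k)$, a nonnegative nondecreasing sequence. Gibbs' inequality and summation by parts give

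$$
H(\mu)\le\sum_j\mu_j\log\frac1{w_j}=a\Big[\ell_1+\sum_{k=1}^{R-1}T_\mu(\phi(k))\,(\ell_{k+1}-\ell_k)\Big].
$$

Likewise, $H(\lambda)=\ell_1+\sum_{k=1}^{R-1}T_\lambda(k)(\ell_{k+1}-\ell_k)$. Compare the two expressions term by term. ∎

### 5.3 Proof of Theorem 1.2

Let $\lambda$ list the eigenvalues of $\rho$ in nonincreasing order, and use the notation of Algorithm 3. Ky Fan's maximum principle and Theorem 1.1 give

$$
T_\lambda(R_i)\le\tau_i\le\|(I-P_i)\rho\|_{(1)}\le(1+\delta)T_\lambda(r_i),\qquad R_i\le r_i^{1+\delta}.\tag{5.3}
$$

**Lower bounds.** The piecewise linear interpolant of $T_\lambda$ is convex and lies on or below all the points that define $F$. Hence $F\ge T_\lambda\ge0$. Since $F$ is convex, with $F(0)=1$ and $F(N)=0$, the vector $\mu$ is a nonincreasing probability vector with $T_\mu=F$. Lemma 5.1, with $a=c=1$ and the roles reversed, gives $S(\rho)\le\widehat S$. The inequality $T_\mu\ge T_\lambda$ also gives $\operatorname{rank}(\rho)\le\widehat R$.

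**Upper bounds.** Set $a=(1+\delta)^2$. For $1\le k\le N$, let $r_i$ be the first grid point with $r_i\ge k$. The definition of the grid ensures that $r_i\le k^{1+\delta}$, so $R_i\le\lfloor k^a\rfloor$. By (5.3),

$$
T_\mu(\lfloor k^a\rfloor)\le F(R_i)\le\tau_i\le(1+\delta)T_\lambda(k).
$$

For $k>N$, both tails vanish. Lemma 5.1 now gives $\widehat S\le(1+\delta)^3S(\rho)\le(1+\varepsilon)S(\rho)$. Taking $k=\operatorname{rank}(\rho)$ gives $\widehat R\le\operatorname{rank}(\rho)^a\le\operatorname{rank}(\rho)^{1+\varepsilon}$.

**Cost.** Until the grid reaches $N$, we have $r_{i+1}+1>(r_i+1)^{1+\delta}$. There are thus $O(\varepsilon^{-1}\log(nd))$ calls to Theorem 1.1. ∎

## 6. Hardness at high accuracy

This section proves Theorem 3.2. We encode a circuit with a cyclic clock, as in [12]. See [7] for related DQC1-hardness results for spectral sums.

### 6.1 Encoding a trace in an entropy

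Let $U=U_t\cdots U_1$ be a circuit of two-qubit gates on $\nu$ qubits. Pad it with identities so that $t\ge2$ is a power of two. Add a clock register, for a total of $n_0=\nu+\log_2t$ qubits, and set $N_0=2^{n_0}$. For real $\theta$, define

$$
W=\mathrm e^{\mathrm i\theta/t}\sum_{c=0}^{t-1}e_{c+1\bmod t}\,e_c^*\otimes U_{c+1},\qquad A_\theta=\frac{I-W}{\sqrt{2N_0}},\qquad\rho_\theta=A_\theta A_\theta^*=\frac{2I-W-W^*}{2N_0}.
$$

The matrix $W$ is unitary, and each of its $t$ terms is an MPO of bond dimension at most four. Thus $A_\theta$ and $\rho_\theta$ have bond dimension at most $8t+1$.

Write $z_s=2^{-\nu}\operatorname{tr}(U^s)$. Then $\operatorname{tr}(W^j)=0$ unless $t$ divides $j$, and $\operatorname{tr}(W^{st})=N_0\mathrm e^{\mathrm is\theta}z_s$. In particular, $\operatorname{tr}\rho_\theta=1$.

The Fourier series $\log(2-2\cos x)=-\sum_{j\ne0}\mathrm e^{\mathrm ijx}/|j|$ gives

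$$
(2-2\cos x)\log(2-2\cos x)=2-3\cos x+\sum_{|j|\ge2}\frac{2\,\mathrm e^{\mathrm ijx}}{|j|(j^2-1)}.
$$

The series converges absolutely, so the identity holds at every $x$. Averaging over the eigenphases of $W$ yields

$$
S(\rho_\theta)=\log(2N_0)-1-\sum_{s\ne0}c_sz_s\mathrm e^{\mathrm is\theta},\qquad c_s=\frac1{|s|t(s^2t^2-1)}.
$$

Take $\theta_l=2\pi l/J$ for an integer $J\ge3$. Since $|z_s|\le1$ and $c_s\le c_1|s|^{-3}$,

$$
-\frac1{c_1J}\sum_{l=0}^{J-1}\mathrm e^{-\mathrm i\theta_l}S(\rho_{\theta_l})=\sum_{s\equiv1\ (\mathrm{mod}\ J)}\frac{c_s}{c_1}z_s=z_1+O(J^{-2}).
$$

Also $c_1\ge t^{-3}$. To estimate the normalized trace $z_1$, it therefore suffices to estimate polynomially many entropies $S(\rho_\theta)$ to inverse-polynomial additive error.

### 6.2 Amplification by tensor powers

Fix $\theta$, and write $S=S(\rho_\theta)$. Place $M\ge8t+1$ copies side by side. The chain has $n=Mn_0$ sites, and its bond dimension is unchanged, so $D\le n$.

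**Task (a).** We have $S(\rho_\theta^{\otimes M})=MS$. Solving task (a) determines $S$ to error $n_0^{1-\delta}M^{-\delta}$. A polynomially large $M$ makes this small enough.

**Task (b).** Draw an eigenvalue $\lambda$ of $\rho_\theta$ with probability equal to its value. Then $\mathbb E\log(1/\lambda)=S$ and $\mathbb E[1/\lambda]\le N_0$. Concavity of $\log^2(x+\mathrm e)$ on $x\ge0$ gives

$$
\mathbb E\log^2(1/\lambda)\le\log^2(N_0+\mathrm e)\le(n_0+1)^2.
$$

Set $\Delta=4(n_0+1)\sqrt M$. By Chebyshev's inequality, the eigenvalues of $\rho_\theta^{\otimes M}$ in $[\mathrm e^{-MS-\Delta},\mathrm e^{-MS+\Delta}]$ have total mass at least $15/16$. The tail sums $T$ of this matrix therefore satisfy

$$
T(r)\le\tfrac1{16}\quad\text{if }r\ge\mathrm e^{MS+\Delta},\qquad T(r)>\tfrac14\quad\text{if }r\le\tfrac14\mathrm e^{MS-\Delta}.\tag{6.1}
$$

Here $T(r)$ is also the optimal squared Frobenius error of a rank-$r$ approximation to $A=A_\theta^{\otimes M}$.

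Solve task (b) for $r=1,2,4,\dots,2^n$, and compute each error by contraction. Let $r$ be the smallest value for which $\|A-\widehat A\|_{\rm F}^2\le1/4$. The first part of (6.1) gives $r\le2\mathrm e^{MS+\Delta}$. The second part gives $r\exp(n^{1-\delta})>\frac14\mathrm e^{MS-\Delta}$. Consequently,

$$
\Big|\frac{\log r}M-S\Big|\le\frac{\Delta+n^{1-\delta}+\log4}M.
$$

Again, a polynomially large $M$ gives any prescribed inverse-polynomial accuracy. ∎
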